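# An Ornstein isomorphism theorem for type III Bernoulli actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the noncommutative Bernoulli actions of a countably infinite amenable group whose base is a type I factor with a faithful normal state. Two such actions are conjugate exactly when the base states have the same entropy and their eigenvalue ratios generate the same group. This answers a question of Vaes and Verraedt for all type I bases. It also extends the recent Nicoara–Popa classification of Connes–Størmer shifts from $\mathbb Z$ to all infinite amenable groups, and from finite to countable bases. The proof builds quantum couplings by composition rules and shows that a generic stationary coupling of this kind is an isomorphism.

## 1. The problem and the results

An *alphabet* is a nonempty finite or countable set $A$ with weights $w(a)>0$ of sum 1. Products of alphabets carry product weights. Put
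$$H(A)=-\sum_a w(a)\log w(a)\in[0,\infty],\qquad \Gamma_A=\langle w(a)/w(a'):a,a'\in A\rangle\le\mathbb R_{>0}.$$
Let $N_A=\mathcal B(\ell^2A)$, with the state $\varphi=\operatorname{Tr}(\rho_A\,\cdot)$, where $\rho_A=\operatorname{diag}(w(a))$. Every type I factor with a faithful normal state has this form. We write $\varphi$ for all these states and their products. The matrix unit $e_{aa'}$ has *charge* $w(a)/w(a')$.

A countably infinite group $G$ acts by left translation on
$$M_A=\overline{\bigotimes}_{g\in G}(N_A,\varphi).$$
This is the *noncommutative Bernoulli action*. The factor $M_A$ is of type III unless all weights are equal. An operator is *local* if it lies in $N_{A^F}$ for some finite $F\subset G$.

For a subgroup $\Lambda\le\mathbb R_{>0}$, let $M_A(\Lambda)$ be the von Neumann algebra generated by the local matrix units with charge in $\Lambda$. It contains the diagonal $L^\infty(A^G)$. We have $M_A(\Gamma_A)=M_A$. The algebra $M_A(\{1\})$ is the centralizer of $\varphi$. When $|A|\ge2$ it is the hyperfinite II₁ factor, and the action on it is the *Connes–Størmer Bernoulli action*.

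### Previous results

Ornstein [O] and Ornstein–Weiss [OW] classified classical Bernoulli actions of $\mathbb Z$ and of infinite amenable groups by entropy. For $G=\mathbb Z$, Connes–Størmer [CS] and Connes–Narnhofer–Thirring [CNT] showed that entropy is an invariant of the noncommutative actions.

The action on $M_A$ has a second invariant: $\Gamma_A$ is the point spectrum of the modular operator. Vaes and Verraedt [VV, Introduction] ask:

> "do equal entropy and equal point spectrum imply conjugacy of the actions? In other words, is there a noncommutative Ornstein theorem? This is a 'classical' problem that is open for the group $\mathbb Z$."

The strongest earlier result I know is that of Nicoara and Popa [NP], from December 2026. For $G=\mathbb Z$ and finite alphabets, they prove that entropy classifies the actions on the *centralizers*, by conjugacies that preserve the diagonals. Their theorem does not cover the type III algebras, and they point out that their isomorphism cannot be induced to larger groups. Earlier, Hamachi and Keane obtained equivariant embeddings between shifts with uniform weights (see [NP, §1]).

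### New results

**Theorem.** Let $G$ be a countably infinite amenable group. Let $A,B$ be alphabets with at least two letters, and let $\Lambda\le\Gamma_A$ and $\Lambda'\le\Gamma_B$.

**(a)** The actions on $M_A(\Lambda)$ and $M_B(\Lambda')$ are conjugate if and only if $H(A)=H(B)$ and $\Lambda=\Lambda'$. The conjugacy preserves the states, and can be chosen to carry one diagonal onto the other.

**(b)** There is an equivariant unital normal embedding $M_B(\Lambda')\to M_A(\Lambda)$, with a $\varphi$-preserving conditional expectation onto its range, if and only if $H(B)\le H(A)$ and $\Lambda'\subset\Lambda$.

Part (b) is a noncommutative Sinai factor theorem. The two extreme choices of $\Lambda$ in (a) give the following, again for alphabets with at least two letters.

**Corollary A.** For countably infinite amenable $G$, the pair $(H(A),\Gamma_A)$ is a complete conjugacy invariant of $G\curvearrowright M_A$. Equality of these pairs implies conjugacy for every countable group that contains an infinite amenable subgroup.

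**Corollary B.** Connes–Størmer Bernoulli actions of a countably infinite amenable group, with finite or countable bases, are classified by their entropy in $(0,\infty]$.

For example, the weights $(\frac12,\frac14,\frac18,\dots)$ and $(\frac12,\frac14,\frac1{16},\frac1{16},\frac1{16},\frac1{16})$ both have entropy $\log4$ and ratio group $2^{\mathbb Z}$. So a lattice of independent thermal oscillators is isomorphic to a lattice of independent six-level systems.

To my knowledge, Corollary A is new already for $\mathbb Z$ and matrix algebras, and Corollary B is new already for $\mathbb Z^2$. Amenability cannot be dropped from Corollary B: for infinite property (T) groups the action on the centralizer remembers $\Gamma_A$ [P]. Vaes and Verraedt also raise the case of bases that are not of type I, and the invariance of entropy for sofic groups. I do not treat these.

### Method and credit

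We use couplings in the sense of Barthe, Hsu, Ying, Yu and Zhou [BHYYZ]. They relate two quantum systems by exhibiting a possibly entangled *quantum coupling*, assembled by rules for unitaries, discarding, sequencing and case statements. We give similar rules for a class of couplings and track how much $L^2$-norm each coupling loses. A coupling that loses nothing in either direction is an isomorphism.

Sections 2–4 show that a coupling can be made nearly lossless on many copies, with almost no change on a single copy. Sections 5–6 make this construction equivariant and apply Baire's theorem, as Burton and Rothstein did for classical joinings (see [BKS, HKS]). Other borrowed devices are credited where they appear. The proof uses neither Ornstein's theorem nor [NP].

## 2. Reversible couplings

Let $L_A$ and $\mathcal H_A$ be the completions of $N_A$ and $M_A$ for $\langle x,y\rangle=\varphi(x^*y)$. On $L_A$,
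$$\|x\|_2^2=\sum_{a,a'}|x_{aa'}|^2w(a').$$
Let $L_A(\Lambda)$ and $\mathcal H_A(\Lambda)$ be the closed spans of the (local) matrix units with charge in $\Lambda$. These are spectral subspaces of the modular operator, since a matrix unit is an eigenvector with eigenvalue its charge.

Takesaki's theorem says that a unital von Neumann subalgebra admits a $\varphi$-preserving conditional expectation exactly when it is invariant under the modular group. Its own modular group is then the restriction. In particular,
$$M_A(\Lambda)=M_A\cap\mathcal H_A(\Lambda).\tag{1}$$
The diagonal is likewise the intersection of $M_A$ with its $L^2$-closure.

A *coupling* is a normal, unital, completely positive, state-preserving map $\Phi:N_B\to N_A$. This is the channel form of the notion in [BHYYZ]: the formula
$$\operatorname{Tr}\big(\varrho\,(x\otimes y)\big)=\operatorname{Tr}\big(\rho_A^{1/2}x^{\mathsf T}\rho_A^{1/2}\Phi(y)\big)$$
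defines a joint state $\varrho$ with partial traces $\rho_A$ and $\rho_B$. A coupling extends to a contraction $L_B\to L_A$. The *weak topology* on couplings is the weak operator topology on these contractions.

The *loss* of a contraction $\Phi$ at $y$ is
$$\ell(\Phi,y)=\|y\|_2^2-\|\Phi y\|_2^2.$$
Its square root is a seminorm in $y$, bounded by $\|y\|_2$. To make the loss small on a finite subset of $L_B(\Lambda)$, it therefore suffices to make it small enough on finitely many matrix units with charge in $\Lambda$. Also,
$$\ell(\Phi_2\Phi_1,y)=\ell(\Phi_1,y)+\ell(\Phi_2,\Phi_1y).\tag{2}$$

Let $Z,Z'$ be alphabets and let $U:A\times Z\to B\times Z'$ be a weight-preserving bijection. Viewing $U$ as a unitary, set
$$\Phi_U(y)=(\mathrm{id}\otimes\varphi)\big(U^*(y\otimes1)U\big).$$
We call such couplings *reversible*, with *input ancilla* $Z$. The $(a,a')$ entry of $\Phi_U(e_{bb'})$ is
$$\pi_U(a,a';b,b')=\Pr_{z\in Z}\big[\exists z':\ U(a,z)=(b,z'),\ U(a',z)=(b',z')\big].\tag{3}$$
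Thus the entries compare two runs of $U$ with shared randomness. They are nonnegative. Formula (3) also shows that $\Phi_U$ preserves charges and sends diagonal operators to diagonal operators.

**Lemma 1 (composition rules).** The following are reversible couplings.

1. Conjugations by weight-preserving bijections, inclusions $y\mapsto y\otimes1$, expectations $\mathrm{id}\otimes\varphi$, and the independent coupling $\mathrm{ind}(y)=\varphi(y)1$.
2. Hilbert space adjoints, tensor products and compositions of reversible couplings.
3. Case statements $y\mapsto\sum_{j=1}^n\Phi_j(y)\otimes1_{C_j}$, where the $\Phi_j:N_B\to N_A$ are reversible and $C_1,\dots,C_n$ partition an alphabet $C$.

*Proof.* The adjoint of $\Phi_U$ is $\Phi_{U^{-1}}$. For tensor products and compositions, run the bijections in parallel or in sequence, with independent ancillas. Conjugations and inclusions are immediate, and the rest of item 1 follows from item 2.

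For item 3, let $\Phi_j$ come from $U_j:A\times Z_j\to B\times Z_j'$. Applying $U_j$ when the $C$-coordinate lies in $C_j$ gives the required bijection
$$A\times C\times\prod_jZ_j\longrightarrow B\times\bigsqcup_j\Big(C_j\times Z_j'\times\prod_{i\ne j}Z_i\Big).\qquad\blacksquare$$

**Lemma 2 (completion).** Let $V:D\to D'$ be a weight-preserving bijection between sets $D\subset A\times Z$ and $D'\subset B\times Z'$ of mass $d$. Define $\pi_V$ as in (3). There is a reversible coupling $\Phi$, with input ancilla $Z\times B\times Z'$, such that
$$d\,\pi_V(a,a';b,b')\le\Phi(e_{bb'})_{aa'}\le\pi_V(a,a';b,b')+(1-d)\Big(1+\frac1{w(a)}+\frac1{w(a')}\Big).$$

*Proof.* Define a map $(A\times Z)\times(B\times Z')\to(B\times Z')\times(A\times Z)$ by
$$(v,v')\mapsto\begin{cases}(Vv,V^{-1}v')&\text{on }D\times D',\\(v',v)&\text{elsewhere.}\end{cases}$$
It is a weight-preserving bijection. When $v'\in D'$ and $(a,z),(a',z)\in D$, the event in (3) holds for this bijection exactly when it holds for $V$. The bounds follow from $\Pr[v'\in D']=d$ and $\Pr_z[(a,z)\notin D]\le(1-d)/w(a)$. ∎

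Two pieces of notation will be used throughout. The map $\iota_i$ is the inclusion of the $i$-th factor into a tensor power, so $\iota_i^*$ integrates out the other factors. The finite alphabet $A_{(n)}$ is obtained by enumerating $A$ and merging all letters after the $n$-th into one. Note that $H(A_{(n)})\uparrow H(A)$.

## 3. Embedding with spare entropy

**Lemma 3.** Suppose $H(B)<H(A)$. For every finite $Y\subset L_B(\Gamma_A)$ and $\varepsilon>0$, there are $k$ and a reversible $\Psi:N_{B^k}\to N_{A^k}$ such that $\ell(\Psi\iota_i,y)<\varepsilon$ for all $i\le k$ and $y\in Y$.

*Proof.* We may assume that $Y$ consists of matrix units. Their charges generate a subgroup of $\Gamma_A\cap\Gamma_B$ isomorphic to some $\mathbb Z^r$. Choose a box $J$ in this subgroup with
$$|J\cap\lambda^{-1}J|\ge(1-\varepsilon/2)|J|\tag{4}$$
for each of those charges $\lambda$. A box tiles $\mathbb Z^r$, so we can write $\mathbb R_{>0}=\bigsqcup_{t\in\mathcal T}tJ$. The box stays fixed, and all limits below are as $k\to\infty$.

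*Step 1: almost invariance.* Let $\mu$ and $\nu$ be the laws of the weight of a random word in $A^k$ and $B^k$. For $\lambda\in\Gamma_A$,
$$\sum_\gamma|\mu(\lambda\gamma)-\mu(\gamma)|\to0.\tag{5}$$
By the triangle inequality it suffices to check this for $\lambda=w(a)/w(a')$ with $a\ne a'$. Condition on the set of positions carrying $a$ or $a'$, and on the other letters. The weight is then a constant times $\lambda^X$, where $X$ is binomial. The number of trials tends to infinity in probability, so the $\ell^1$-distance between the laws of $X$ and $X+1$ tends to zero on average. This proves (5).

The same holds for $\nu$ and $\lambda\in\Gamma_B$, also after conditioning on one letter of the word. Applying these facts to the ratios of elements of $J$ gives
$$\sum_{t\in\mathcal T}\min_{j\in J}\mu(tj)\to\frac1{|J|},\qquad\beta:=\max_{j\in J}\sum_{s\in\mathcal T}\nu(sj)\to\frac1{|J|}.$$
Put $m_t=\beta^{-1}\min_j\mu(tj)$. Since $\beta\ge1/|J|$, we have $\sum_tm_t\le1$. Moreover $\sum_tm_t\to1$.

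*Step 2: packing.* Fix $H(B)<h<h'<H(A)$. Partition $B^k$ into the cells
$$C_s=\{\mathbf b:w(\mathbf b)\in sJ\},\qquad s\in\mathcal T.$$
Let $\mathcal T_B$ be the finite set of $s$ for which $C_s$ contains a word of weight at least $e^{-kh}$. By the law of large numbers, these cells have total mass $1-o(1)$.

Let $\mathcal T_A$ be the set of $t\in\mathcal T$ such that, for every $j\in J$, at least $e^{kh'}$ words of $A^k$ have weight $tj$. With probability $1-o(1)$, a random word of $A^k$ has at least $e^{kh'}$ rearrangements. This follows from the law of large numbers and Stirling's formula, applied to an $A_{(n)}$ of entropy greater than $h'$. Hence the weights shared by fewer than $e^{kh'}$ words have $\mu$-mass $o(1)$, and
$$\sum_{t\in\mathcal T_A}m_t\to1.$$

For $s\in\mathcal T_B$ and $t\in\mathcal T_A$ we have $m_ts/t\ge c\,e^{k(h'-h)}$, where $c>0$ depends only on $J$. Let $R_s$ be a weighted set containing, for each $t\in\mathcal T_A$, exactly $\lfloor m_ts/t\rfloor$ points of weight $t/s$. Its mass is at most 1, and tends to 1 uniformly in $s\in\mathcal T_B$.

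Every point of $\bigsqcup_{s\in\mathcal T_B}C_s\times R_s$ has weight $tj$ for a unique pair $t\in\mathcal T_A$, $j\in J$. The points of weight $tj$ have total mass at most
$$\sum_s\nu(sj)m_t\le\beta m_t\le\mu(tj).$$
So there is a weight-preserving injection
$$f:\bigsqcup_{s\in\mathcal T_B}C_s\times R_s\to A^k.$$
Its image has mass $1-o(1)$.

*Step 3: storing the remainder.* We store the $R_s$-coordinate on a stack of random height. This is a classical form of embezzlement, as in [LTW].

Enlarge $R_s$ to an alphabet $\bar R_s$ by adding at most one point. Let $Z_s=\bigsqcup_{l=1}^k\bar R_s^{\,l}$, with product weights divided by $k$, and let $Z=\prod_{s\in\mathcal T_B}Z_s$. For $\mathbf b\in C_s$, $r\in R_s$, and $z\in Z$ with $z_s$ of length less than $k$, put
$$V\big(f(\mathbf b,r),z\big)=\big(\mathbf b,\ z\text{ with }r\text{ appended to }z_s\big).$$
This map preserves weights. It is injective, because $\mathbf b$ determines $s$ and $r$ can then be read off the stack. Its domain has mass $1-o(1)$. Let $\Psi$ be its completion from Lemma 2.

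*Step 4: the loss.* Let $e_{bb'}\in Y$ have charge $\lambda$. For a word $\mathbf b'$ with $i$-th letter $b'$, let $\mathbf b$ be the word with that letter replaced by $b$. Then $\iota_ie_{bb'}=\sum_{\mathbf b'}e_{\mathbf b\mathbf b'}$.

Call $\mathbf b'$ *interior* if $\mathbf b$ and $\mathbf b'$ lie in the same cell $C_s$ with $s\in\mathcal T_B$. By Step 1, conditionally on the $i$-th letter, the $J$-component of $w(\mathbf b')$ is asymptotically uniform. By (4), the interior words have mass at least $(1-\varepsilon/2)w(b')-o(1)$.

Let $\mathbf b'\in C_s$ be interior and let $r\in R_s$. The runs of $V$ on $f(\mathbf b,r)$ and $f(\mathbf b',r)$ append the same letter to the same stack. By Lemma 2, the corresponding entry of $\Psi\iota_ie_{bb'}$ is at least $1-o(1)$, uniformly. Summing over $\mathbf b'$ and $r$ gives
$$\|\Psi\iota_ie_{bb'}\|_2^2\ge(1-\varepsilon/2)w(b')-o(1),$$
uniformly in $i$. Since $\|e_{bb'}\|_2^2=w(b')$, any large $k$ works. ∎

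## 4. Making a given coupling nearly lossless

Lemma 3 gives one nearly lossless coupling. We need one with prescribed behaviour on single copies.

Call a coupling $\Phi:N_B\to N_A$ *amplifiable* if the following holds. For every $m\ge1$, finite $Y\subset L_{B^m}(\Gamma_A)$ and $\varepsilon>0$, there are $k$ and a reversible $\Psi:N_{B^m}^{\otimes k}\to N_{A^m}^{\otimes k}$ with
$$\iota_i^*\Psi\iota_i=\Phi^{\otimes m},\qquad\ell(\Psi\iota_i,y)<\varepsilon\qquad(i\le k,\ y\in Y).$$

**Lemma 4.**

1. Inclusions and conjugations by weight-preserving bijections are amplifiable.
2. If $H(B)<H(A)$ and $\Gamma_C\subset\Gamma_A$, then $\mathrm{id}\otimes\mathrm{ind}:N_{C\times B}\to N_{C\times A}$ is amplifiable.
3. If $\Phi_1:N_B\to N_C$ and $\Phi_2:N_C\to N_A$ are amplifiable and $\Gamma_A\subset\Gamma_C$, then $\Phi_2\Phi_1$ is amplifiable.

*Proof.* For item 1, take $k=1$.

For item 2, note that $\Gamma_{C\times A}=\Gamma_A$. If a matrix unit $x\otimes y$ of $N_{C^m\times B^m}$ has charge in $\Gamma_A$, then so does $y$. Lemma 3 for $B^m$ and $A^m$ gives a coupling $\Psi_0$ on $k$ copies with small loss on any finite set of such $y$. On $2k$ copies, take $\Psi_0\otimes\Psi_0$ followed by the exchange of the two halves. The losses are unchanged. The image of each factor now lies in the opposite half, so each single-copy compression is $\mathrm{ind}$. Tensor this map with the identity on the $C$-coordinates.

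For item 3, choose $\Psi_1$ on $k_1$ copies for the data $(\Phi_1,m,Y,\varepsilon/2)$. Reversible couplings preserve charges, so
$$Y'=\{\Psi_1\iota_iy:i\le k_1,\ y\in Y\}\subset L_{C^{mk_1}}(\Gamma_A).$$
Choose $\Psi_2$ on $k_2$ copies for $(\Phi_2,mk_1,Y',\varepsilon/2)$, and put $\Psi=\Psi_2\circ\Psi_1^{\otimes k_2}$. For the $i$-th factor of the $j$-th group,
$$\Psi\iota_j\iota_i=(\Psi_2\iota_j)(\Psi_1\iota_i).$$
By (2), the loss on $Y$ is less than $\varepsilon$. The compression is
$$\iota_i^*\Phi_2^{\otimes mk_1}\Psi_1\iota_i=\Phi_2^{\otimes m}\iota_i^*\Psi_1\iota_i=(\Phi_2\Phi_1)^{\otimes m}.\qquad\blacksquare$$

The next proof reuses one ancilla many times, in the spirit of catalysis in quantum information theory.

**Proposition 5.** Suppose $H(B)\le H(A)$ and $H(A)>0$. Let $\mathcal U$ be a weakly open set containing a reversible coupling $\Phi:N_B\to N_A$. Let $Y\subset L_B(\Gamma_A)$ be finite and let $\varepsilon>0$. Then there are $k$ and a reversible $\Psi:N_{B^k}\to N_{A^k}$ such that at least $(1-\varepsilon)k$ indices $i$ are *good*, meaning that
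$$\iota_i^*\Psi\iota_i\in\mathcal U\quad\text{and}\quad\ell(\Psi\iota_i,y)<\varepsilon\ \text{ for all }y\in Y.$$

*Proof.* Let $\Phi$ come from $U:A\times Z\to B\times Z'$.

*Case 1: $B$ and $Z$ are finite.* Here we obtain $\iota_i^*\Psi\iota_i=\Phi$ at the good indices.

Let $\Gamma$ be the countable group generated by $\Gamma_A,\Gamma_B,\Gamma_Z,\Gamma_{Z'}$. There is an alphabet $C$ of finite entropy with $\Gamma_C=\Gamma$. If $\Gamma$ is trivial, take a point. Otherwise choose generators $\gamma_n\le2^{-n}$ of $\Gamma$, and take weights proportional to $1,\gamma_1,\gamma_2,\dots$.

Fix $l$ with $l/(l+1)>1-\varepsilon$. Put
$$Z_1=Z^l\times C,\qquad Z_2=Z'^{\,l}\times A\times C.$$
Running $l$ copies of $U$ gives a weight-preserving bijection $U_1:A^{l+1}\times Z_1\to B^l\times Z_2$, with $\Phi_{U_1}(y)=\Phi^{\otimes l}(y)\otimes1$. Both $Z_1$ and $Z_2$ have ratio group $\Gamma$. Furthermore $H(Z_1)<\infty$, and
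$$H(Z_2)=H(Z_1)+(l+1)H(A)-lH(B)>H(Z_1).$$

Let $\mathsf R$ be the composite
$$N_{B^l\times Z_1}\xrightarrow{\ \mathrm{id}\otimes\mathrm{ind}\ }N_{B^l\times Z_2}\xrightarrow{\ U_1^*(\cdot)U_1\ }N_{A^{l+1}\times Z_1}.$$
By Lemma 4 it is amplifiable, even after tensoring with the identity on any number of copies of $N_A$ and $N_B$. It satisfies
$$(\mathrm{id}\otimes\varphi)\circ\mathsf R=\Phi_{U_1}\circ(\mathrm{id}\otimes\varphi).\tag{6}$$

Choose an integer $s\ge1$ with $sH(A)>H(Z_1)$. For any $n$, consider the chain
$$N_{B^{ln}}\hookrightarrow N_{B^{ln}\times Z_1}\to\cdots\to N_{A^{(l+1)n}\times Z_1}\xrightarrow{\ \mathrm{id}\otimes\mathrm{ind}\ }N_{A^{(l+1)n}\times A^s}.$$
The middle arrows apply $\mathsf R$ to each of the $n$ groups $B^l$ in turn, always with the same $Z_1$-coordinate. Every arrow is amplifiable. The intermediate alphabets have ratio group $\Gamma$, and the last has ratio group $\Gamma_A\subset\Gamma$. So the composite is amplifiable. By (6), after reordering coordinates, it equals $y\mapsto\Phi^{\otimes ln}(y)\otimes1$.

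Apply amplifiability with $m=1$, testing the copies of $Y$ at all $ln$ positions. This gives a reversible coupling from $lnk'$ copies of $N_B$ to $k=((l+1)n+s)k'$ copies of $N_A$, for some $k'$. Add copies of $N_B$ at the unused positions and precompose with the expectation that integrates them out. The proportion of good indices is at least $ln/((l+1)n+s)$. This exceeds $1-\varepsilon$ for large $n$.

*Case 2: general $B$ and $Z$.* Restrict $U$ to those $(a,z)$ for which $z$ and both components of $U(a,z)$ are among the first $n$ letters of their alphabets. This is a partial bijection from $A\times Z_{(n)}$ to $B_{(n)}\times Z'_{(n)}$, of mass tending to 1. Lemma 2 completes it to a coupling $\Phi_n:N_{B_{(n)}}\to N_A$ with finite input ancilla. For fixed $b,b'$, we have $\Phi_n(e_{bb'})\to\Phi(e_{bb'})$ entrywise.

Similarly, complete the identity on the first $n$ letters to a reversible $\Pi_n:N_B\to N_{B_{(n)}}$. The $(b,b')$ entry of $\Pi_ne_{bb'}$ tends to 1. Since $\Pi_n$ is a contraction, $\|\Pi_ne_{bb'}-e_{bb'}\|_2\to0$.

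Hence $\Phi_n\Pi_n\to\Phi$ weakly, and $\ell(\Pi_n,y)\to0$ for every $y$. Fix $n$ with $\Phi_n\Pi_n\in\mathcal U$ and $\ell(\Pi_n,y)<\varepsilon/2$ on $Y$. Apply Case 1 to $\Phi_n$, $\Pi_nY$ and $\varepsilon/2$, and precompose with $\Pi_n^{\otimes k}$. Equation (2) finishes the proof. ∎

## 5. Tilings and markers

From here until the proof of the corollaries, $G$ is countably infinite and amenable, with identity $e$. To use Proposition 5 equivariantly, we must cut $G$ into blocks. We must also read the blocks from the system itself while barely disturbing it.

**Lemma 6 (tilings).** Let $K\ni e$ be a finite subset of $G$ and let $\varepsilon>0$. There is a finite family $\mathcal S$ of nonempty finite subsets of $G$ with the following property. Suppose each $S\in\mathcal S$ is given an integer $k_S\ge1$ and a set of at least $(1-\varepsilon)k_S$ good indices in $\{1,\dots,k_S\}$. Then there is a measurable equivariant rule assigning to each $u\in[0,1]^G$ a family of *blocks*, such that:

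1. Each block consists of a shape $S\in\mathcal S$ and a list $c_1,\dots,c_{k_S}\in G$. All the *tiles* $c_iS$, over all blocks, are disjoint.
2. There is a finite $Q\supset K$ such that the blocks meeting $K$ lie in $Q$ and are determined by $u|_Q$.
3. For i.i.d. uniform $u$, with probability at least $1-3\varepsilon$, the set $K$ lies in a single tile whose index is good.

*Proof.* We use min-wise hashing [B]. For finite nonempty $F\subset G$, let $c_F(g)$ be the point of $gF$ where $u$ is smallest, left undefined in case of a tie. For i.i.d. uniform $u$, the map $c_F$ is constant on a finite set $K'$ with probability at least
$$\Big|\bigcap_{g\in K'}gF\Big|\Big/|K'F|.\tag{7}$$
This tends to 1 along a left Følner sequence. Choose $F$ so that it exceeds $1-\varepsilon$ for $K'=K$, and let $\mathcal S$ consist of the nonempty subsets of $F^{-1}$. Each nonempty fibre $c_F^{-1}(c)$ equals $cS$ for a unique $S\in\mathcal S$. Call $c$ its centre and $S$ its shape.

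Given the $k_S$, take a second finite set $F'$. For each $d\in G$ and $S\in\mathcal S$, list the centres $c$ of fibres of shape $S$ with $c_{F'}(c)=d$. Order them by the position of $d^{-1}c$ in a fixed enumeration of $G$. Cut this list into blocks of length $k_S$, leaving fewer than $k_S$ fibres over. This rule is equivariant and satisfies items 1 and 2.

For item 3 we use the mass transport principle: for an equivariant random function $m\ge0$, we have $\mathbb E\sum_gm(e,g)=\mathbb E\sum_gm(g,e)$. Each $d$ accounts for at most $L=\sum_Sk_S|S|$ leftover sites, so
$$\Pr[e\text{ is left over}]\le L\Pr[e\in c_{F'}(G)]=L\,\mathbb E\frac1{|c_{F'}^{-1}(c_{F'}(e))|}.$$
Since $G$ is infinite, (7) makes this less than $\varepsilon$ for suitable $F'$. Mass transport within blocks shows that $e$ lies in a tile with a bad index with probability at most $\varepsilon$. Adding the three failure probabilities gives item 3. ∎

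For the next lemma we use two independent copies of the system. We move the marker process exactly from one copy to the other by swapping them on a sparse set. Markers are standard in classical coding [KS], and the swap is akin to van den Berg's disagreement argument [vdB].

**Lemma 7 (markers).** Let $|A|\ge2$, let $Q\subset G$ be finite and let $\varepsilon>0$. There are an equivariant finite-range map $\xi:A^G\to\{0,1\}^G$ and an equivariant involutive automorphism $\sigma$ of the local operators in $M_A\,\bar\otimes\,M_A$ such that:

1. For $g\ne g'$, almost surely $\xi_{gt}\ne\xi_{g't}$ for some $t\in G$.
2. For each finite $F$, the restriction of $\sigma$ to $N_{(A\times A)^F}$ is conjugation by a weight-preserving permutation of $(A\times A)^{F'}$, for some finite $F'\supset F$.
3. $\sigma(1\otimes f)=f\otimes1$ for every function $f$ of finitely many $\xi_g$, viewed as a diagonal operator.
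4. There is a local diagonal projection $q$ with $\varphi(1-q)\le\varepsilon^2$ and $\sigma(x\otimes1)q=(x\otimes1)q$ for all $x\in N_{A^Q}$.

*Proof.* Fix distinct letters $a_0,a_1$ and a large finite set $W\ni e$. Define a pattern on $W$ by $p_e=a_1$ and $p_t=a_0$ for $t\ne e$. Put $\xi_g(\omega)=1$ exactly when $\omega_{gt}=p_t$ for all $t\in W$.

For $g\ne g'$, the event $\{\xi_{gt}=1,\ \omega_{g't}=a_0\}$ forces $\xi_{g't}=0$. Its probability is at least $w(a_1)w(a_0)^{|W|}$. Infinitely many of these events depend on disjoint sets of coordinates. This proves item 1.

For a pair $(\omega,\omega')$, call $g$ a *candidate* if $p_t\in\{\omega_{gt},\omega'_{gt}\}$ for all $t\in W$. Let $D$ be the union of the sets $gW$ over all candidates. Let $\sigma_g$ exchange $\omega_g$ and $\omega_g'$ if $g\in D$, and do nothing otherwise.

Exchanges never change the set of candidates. The $\sigma_g$ are therefore commuting, weight-preserving involutions, and $\sigma_g$ involves only the coordinates in $gW^{-1}W$. A local operator $v$ commutes with all but finitely many of them. Define $\sigma(v)$ by conjugating with the product of any finite family containing those exceptions. This gives item 2.

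After all exchanges, the second configuration agrees with $\omega$ on $D$. Every occurrence of the pattern in it, or in $\omega$, is at a candidate and so lies within $D$. These two configurations therefore have the same $\xi$. This proves item 3.

Let $1-q$ be the indicator of the following event: for some $g$ with $gW\cap Q\ne\emptyset$, the candidate condition for $g$ holds at every site of $gW\setminus Q$. With $\kappa=\max_{i=0,1}\big(1-(1-w(a_i))^2\big)<1$,
$$\varphi(1-q)\le|Q|\,|W|\,\kappa^{|W|-|Q|}.$$
This is at most $\varepsilon^2$ for large $W$. The projection $q$ involves no coordinate in $Q$ and commutes with every $\sigma_g$. Where $q=1$, the set $D$ misses $Q$ and does not depend on the coordinates in $Q$. So each $\sigma_gq$ commutes with all operators supported in $Q$. This proves item 4. ∎

## 6. Stationary couplings and sufficiency

Let $E_F$ be the $\varphi$-preserving expectation onto the coordinates in a finite set $F$. Let $\mathcal J(B,A)$ be the set of equivariant contractions $T:\mathcal H_B\to\mathcal H_A$ such that every compression
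$$T_F=E_FT|_{L_{B^F}}$$
is a weak limit of reversible couplings $N_{B^F}\to N_{A^F}$.

This set contains the independent coupling, and it is compact and metrizable in the weak operator topology. Its elements preserve charges and the diagonal subspaces. By Lemma 1, $T\mapsto T^*$ is a homeomorphism onto $\mathcal J(A,B)$.

**Proposition 8.** Suppose $H(B)\le H(A)$ and $|A|\ge2$. Let $y_0\in M_B$ be a local matrix unit with charge in $\Gamma_A$, and let $\delta>0$. Then $\{T:\ell(T,y_0)<\delta\}$ is open and dense in $\mathcal J(B,A)$.

*Proof.* The set is open because the norm is weakly lower semicontinuous.

For density, fix $T\in\mathcal J(B,A)$, finite sets $X\subset M_A$ and $Y\subset M_B$ of local matrix units, and $0<\varepsilon<1/4$. We construct $T'\in\mathcal J(B,A)$ with
$$\ell(T',y_0)\le9\varepsilon,\qquad|\langle x,(T'-T)y\rangle|\le11\varepsilon\quad(x\in X,\ y\in Y).\tag{8}$$
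Let $K\ni e$ be a finite set supporting $X$, $Y$ and $y_0$.

*Step 1: block couplings.* Take $\mathcal S$ from Lemma 6. For $S\in\mathcal S$, only finitely many $c$ satisfy $c^{-1}K\subset S$. Write $c^{-1}x$ for the translate of an operator $x$. Let $\mathcal U_S$ be the weak neighbourhood of $T_S$ defined by
$$|\langle c^{-1}x,(\Phi-T_S)c^{-1}y\rangle|<\varepsilon$$
for these $c$ and all $x\in X$, $y\in Y$. It contains a reversible coupling.

Apply Proposition 5 to $A^S$, $B^S$, $\mathcal U_S$ and the vectors $c^{-1}y_0$. We obtain $k_S$, a coupling $\Psi_S$ and a set of good indices. Lemma 6 now provides the block rule and the set $Q$.

For $u\in[0,1]^G$, define $\Psi^u$ on local operators as a tensor product. Use a copy of $\Psi_S$ on each block of shape $S$, and use $\mathrm{ind}$ at each uncovered site. Then $\Psi^u(N_{B^K})\subset N_{A^Q}$. Let $\mathcal G$ be the event in Lemma 6(3). Since $T$ is equivariant, on $\mathcal G$ we have
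$$\ell(\Psi^u,y_0)<\varepsilon,\qquad|\langle x,(\Psi^u-T)y\rangle|<\varepsilon\quad(x\in X,\ y\in Y).\tag{9}$$

*Step 2: labels from markers.* Take $\xi,\sigma,q$ from Lemma 7 for this $Q$. By Lemma 7(1), there is a finite $R\subset G$ such that the patterns $(\xi_{gt})_{t\in R}$, for $g\in Q$, are pairwise distinct with probability at least $1-\varepsilon$.

As in Abért–Weiss [AW], pick $h:\{0,1\}^R\to[0,1]$ with independent uniform values, and put
$$u_g=h\big((\xi_{gt})_{t\in R}\big).$$
Given any $\xi$ for which those patterns are distinct, $u|_Q$ is i.i.d. uniform. By averaging, we can fix one $h$ for which $\Pr[\mathcal G]\ge1-4\varepsilon$. Now $u$ is an equivariant finite-range function of $\xi$.

*Step 3: the new coupling.* Let the markers of a second copy of $M_A$ choose the block coupling. For local $y$, the function $\omega'\mapsto\Psi^{u(\omega')}(y)$ takes finitely many values $x_j$. Let $f_j$ be the indicator of the set where it equals $x_j$. Each $f_j$ is a function of finitely many $\xi_g$. Define
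$$\Theta(y)=\sum_jx_j\otimes f_j,\qquad T'=(\mathrm{id}\otimes\varphi)\circ\sigma\circ\Theta.$$
The map $T'$ is equivariant. On each $N_{B^F}$, the map $\Theta$ is a case statement as in Lemma 1(3). By Lemmas 1 and 7(2), $T'$ restricts to a reversible coupling of $N_{B^F}$ into some $N_{A^{F'}}$. Hence $T'$ extends to an element of $\mathcal J(B,A)$.

*Step 4: the loss.* Write $\Theta(y_0)=\sum_jx_j\otimes f_j$. Here $x_j\in N_{A^Q}$ and $\|x_j\|\le1$. By (9),
$$\ell(\Theta,y_0)=\mathbb E\,\ell(\Psi^u,y_0)\le5\varepsilon.$$
Put $v=\sigma\Theta(y_0)$ and $v'=\big(\sum_jx_jf_j\big)\otimes1$. Items 3 and 4 of Lemma 7 give $vq=v'q$.

Since $\|v\|\le1$, we have $\|v(1-q)\|_2\le\varepsilon$. The summands of $v'(1-q)$ are supported on disjoint sets of columns, so they are orthogonal, and
$$\|v'(1-q)\|_2^2\le\sum_j\varphi\big((f_j\otimes1)(1-q)\big)\le\varepsilon^2.$$
Thus $v$ is within $2\varepsilon$ of $\mathcal H_A\otimes1$. The map $\mathrm{id}\otimes\varphi$ is the orthogonal projection onto that subspace, and $\sigma$ is isometric. By (2),
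$$\ell(T',y_0)\le5\varepsilon+4\varepsilon^2\le9\varepsilon.$$

*Step 5: closeness.* Let $x\in X$ and $y\in Y$. Lemma 7(4) gives $\|\sigma(x\otimes1)-x\otimes1\|_2\le2\varepsilon$. So $\langle x,T'y\rangle=\langle\sigma(x\otimes1),\Theta y\rangle$ is within $2\varepsilon$ of
$$\langle x\otimes1,\Theta y\rangle=\mathbb E\langle x,\Psi^uy\rangle.$$
By (9), this expectation is within $\varepsilon+2\cdot4\varepsilon$ of $\langle x,Ty\rangle$. This proves (8). ∎

### Sufficiency in the Theorem

Every $T\in\mathcal J(B,A)$ comes from a map of algebras. Choose finite sets $F_n\uparrow G$ and reversible couplings $\Phi_n$ on $F_n$ with $\Phi_nE_{F_n}\to T$ weakly. A pointwise ultraweak cluster point $\theta:M_B\to M_A$ is unital and completely positive, and satisfies $\theta(y)=Ty$ in $\mathcal H_A$. It is equivariant. It preserves the faithful normal states, so it is normal.

Suppose $H(B)\le H(A)$ and $\Lambda'\subset\Lambda$. There are only countably many local matrix units. By Proposition 8 and Baire's theorem, the elements of a dense $G_\delta$ subset of $\mathcal J(B,A)$ have zero loss on all of $\mathcal H_B(\Gamma_A)$. Take such a $T$. Then $T^*T$ is the identity on that subspace.

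For $y\in M_B(\Lambda')$, the operator
$$\theta(y^*y)-\theta(y)^*\theta(y)$$
is positive by the Schwarz inequality, and its value under $\varphi$ is $\ell(T,y)=0$. So it vanishes. By polarization, $\theta$ is a $*$-homomorphism on $M_B(\Lambda')$, and it is injective there.

Because $T$ preserves charges, $\theta$ intertwines the modular groups. By (1), it maps $M_B(\Lambda')$ into $M_A(\Lambda)$. Its range is invariant under the modular group, so Takesaki's theorem gives the conditional expectation. This proves sufficiency in (b).

Now suppose $H(A)=H(B)$ and $\Lambda=\Lambda'$. The same argument applies to $T^*$. The two dense $G_\delta$ sets intersect. For $T$ in the intersection, the maps induced by $T$ and $T^*$ are mutually inverse equivariant $*$-isomorphisms between $M_B(\Lambda)$ and $M_A(\Lambda)$. Both preserve the diagonals. This proves sufficiency in (a). ∎

## 7. Necessity and the corollaries

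It suffices to prove necessity in (b), since a conjugacy gives embeddings in both directions. Let $\theta$ be an embedding as in (b).

The translates of any $y$ converge ultraweakly to $\varphi(y)1$ as $g\to\infty$. So $\varphi$ is the only invariant normal state, and $\theta$ preserves the states. By Takesaki's theorem, $\theta$ intertwines the modular groups. Since $G$ is infinite, every element of $\Lambda'$ is the charge of a local matrix unit. Hence $\Lambda'\subset\Lambda$. Also, $\theta$ maps the diagonal into the centralizer of $\varphi$.

For the entropy inequality we use Nayak's argument for random access codes [N]. We may assume $H(A)<\infty$. Fix $n$ and put $C=B_{(n)}$. For $c\in C$ and $g\in G$, let $f_c^g$ be the image under $\theta$ of the diagonal projection for the letter $c$ at site $g$. Given $0<\varepsilon<1/2$, choose a nonempty finite $K\subset G$ with
$$\sum_c\|E_Kf_c^e\|_2^2\ge1-\varepsilon.$$

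For finite $F\subset G$ and $\mathbf c\in C^F$, put $f_{\mathbf c}=\prod_{g\in F}f^g_{c_g}$. This projection lies in the centralizer, so $\varphi(f_{\mathbf c}\,\cdot)/w(\mathbf c)$ is a state. Draw $\mathbf c$ with probability $w(\mathbf c)$, and prepare a quantum register $\mathsf Q$ in the restriction of that state to $N_{A^{FK}}$.

The average state of $\mathsf Q$ is the product state, of entropy $|FK|H(A)$. For each $g\in F$, the measurement $(E_{gK}f_c^g)_{c\in C}$ on $\mathsf Q$ returns $c_g$ with probability
$$\sum_c\varphi\big(f_c^g\,E_{gK}f_c^g\big)\ge1-\varepsilon.$$
Write $I$ for quantum mutual information and $h_2$ for binary entropy. Then
$$|FK|H(A)\ \ge\ I(\mathbf c:\mathsf Q)\ \ge\ \sum_{g\in F}I(c_g:\mathsf Q)\ \ge\ |F|\big(H(C)-h_2(\varepsilon)-\varepsilon\log|C|\big).$$
The first inequality holds because $\mathbf c$ is classical. The second follows from the chain rule, independence of the $c_g$, and data processing. The third follows from data processing and Fano's inequality.

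By amenability, $|FK|/|F|$ can be taken arbitrarily close to 1. Letting $\varepsilon\to0$ and then $n\to\infty$ gives $H(B)\le H(A)$. This completes the proof of the Theorem. ∎

**Proof of the corollaries.** Corollary B is part (a) with $\Lambda=\Lambda'=\{1\}$. The first assertion of Corollary A is part (a) with $\Lambda=\Gamma_A$ and $\Lambda'=\Gamma_B$.

The second assertion follows by co-induction, as anticipated in [VV]. Let $G_0$ be an infinite amenable subgroup of a countable group $G$, and let $\theta$ be a state-preserving conjugacy for $G_0$. Transport $\theta$ to each coset $tG_0$ by translation by $t$. By $G_0$-equivariance, the result does not depend on the representative $t$. The tensor product over all cosets is a $G$-equivariant isomorphism. ∎
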